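\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\le{\leqslant}
\def\ge{\geqslant}

\newcommand{\eps}{\varepsilon}
\newcommand{\K}{{\bf K}}
\newcommand{\one}{{\bf 1}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}{Assumption}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
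\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[The Dirac sea in honeycomb structures]{Rigorous derivation of the nonlinear dynamics of the Dirac sea in honeycomb structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-dependent Hartree equation for the infinitely many electrons of a two-dimensional honeycomb crystal, with Coulomb repulsion of arbitrary strength and with the Fermi level at the Dirac points. We prove that its macroscopic limit is a massless Dirac-Hartree equation which includes the polarization of the Dirac sea and has no ultraviolet cut-off. The convergence holds for all times and for data of any size, and requires only a bound on the energy and on the number of excitations. As part of the proof, we show that the limiting equation is globally well-posed in its energy space.
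\end{abstract}


\maketitle

\section{Introduction}\label{sec:intro}

The electrons of graphene are commonly described as {\it massless Dirac fermions} which interact through the Coulomb force and move on top of a filled {\it Dirac sea}, cf. \cite{CGPNG}. The underlying theory, however, is non-relativistic. It is built on the operator
\[
H=-\Delta+V_{\rm per}(x),\quad x\in\R^2,
\]
where $V_{\rm per}$ is a honeycomb lattice potential. Fefferman and Weinstein showed that two Bloch bands of $H$ generically touch conically at the vertices $\pm\K$ of the Brillouin zone, at some energy $\mu_\ast$, and that linear wave packets concentrated at such a {\it Dirac point} follow a Dirac equation \cite{FW1,FW2}. Arbunich and Sparber \cite{AS} obtained a nonlinear Dirac equation from the cubic Schr\"odinger equation, locally in time and for smooth, well-prepared data (see \cite{Da} for a one-dimensional analogue). For electrons in graphene they proposed the Hartree model
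\begin{equation}\label{single}
i\eps\partial_t\Psi^\eps=-\eps^2\Delta\Psi^\eps+V_{\rm per}\Big(\frac x\eps\Big)\Psi^\eps+\eps\kappa\Big(\frac1{|\cdot|}\ast|\Psi^\eps|^2\Big)\Psi^\eps,
\end{equation}
and argued formally that, as $\eps\to0$, it leads to the Dirac-Hartree system of \cite{HaMe}.

Equation \eqref{single} describes one wave function in an otherwise empty crystal. In graphene all states below $\mu_\ast$ are occupied. These electrons are the reason why the Dirac point is relevant at all, and they react to any electric field. Our aim is to derive the effective dynamics with all of them taken into account. Let
\begin{equation}\label{heps}
h^\eps=\frac1\eps\Big(-\eps^2\Delta+V_{\rm per}\Big(\frac x\eps\Big)-\mu_\ast\Big),\qquad P^\eps_-=\one(h^\eps<0),
\end{equation}
so that $P_-^\eps$ is the unperturbed Fermi sea. The electrons are described by a density matrix $0\le\gamma^\eps\le1$, which we write as $\gamma^\eps=P^\eps_-+Q^\eps$, and which solves
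\begin{equation}\label{micro}
i\partial_t\gamma^\eps=[h^\eps+W^\eps,\gamma^\eps],\qquad W^\eps=U+\frac\kappa{|\cdot|}\ast\rho_{Q^\eps}.
\end{equation}
Here $\kappa>0$, $U=U(t,x)$ is an external potential, and $\rho_Q(x)=Q(x,x)$ is the density of the perturbation. As in \cite{CDL,CS}, the field of the unperturbed crystal is regarded as part of $V_{\rm per}$. The scaling is that of \eqref{single}. It is not a weak coupling limit: in the microscopic variable $y=x/\eps$ the interaction is $\kappa/|y|$, independently of $\eps$.

Our main result, Theorem \ref{thm:main} below, identifies the limit of \eqref{micro} as
\begin{equation}\label{macro}
i\partial_tQ=[D+W,Q]+[W,P^0_-],\qquad W=U+\frac\kappa{|\cdot|}\ast\rho_Q.
\end{equation}
In this equation $D$ is the massless Dirac operator on $L^2(\R^2;\C^4)$, with two components for each Dirac point, and $P^0_-=\one(D<0)$ is the Dirac sea. We assume that $\mu_\ast$ is a Bloch eigenvalue only at $\pm\K$, which is known for deep potential wells \cite{FLW}. Then {\it every} family of solutions to \eqref{micro} whose initial energy and initial number of electrons and holes stay bounded has a subsequence which converges weakly, for all $t\in\R$, to a solution of \eqref{macro}. If the data converge strongly, for instance if the crystal is initially unperturbed, then on every bounded time interval
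\begin{equation}\label{approx}
\gamma^\eps(t)=P_-^\eps+\cJ^\eps Q(t)(\cJ^\eps)^*+o(1),\qquad W^\eps(t)=W(t)+o(1),
\end{equation}
in the Hilbert-Schmidt norm and in the Coulomb energy norm, respectively. The map $\cJ^\eps$ turns four amplitudes $\alpha_j$ into the wave packet $\sum_j\alpha_j(x)\Phi_j(x/\eps)$, where the $\Phi_j$ are the Bloch waves at the Dirac points. Neither $\kappa$, nor $U$, nor the data need to be small.

If one deletes the term $[W,P_-^0]$ and takes $Q$ of rank one, \eqref{macro} becomes the two-valley form of the system proposed in \cite{AS}. This term, which describes pair creation and vacuum polarization, is as large as the others. It makes the energy nonnegative, and it screens weak fields according to the dielectric function
\begin{equation}\label{diel}
\epsilon(z,q)=1+\frac{\pi\kappa}4\frac{|q|}{\sqrt{v^2|q|^2-z^2}},
\end{equation}
where $v$ is the Fermi velocity. Formula \eqref{diel} is well known in physics \cite{GGV,WSSG}, and we obtain it here from the Schr\"odinger model.

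Equation \eqref{macro} is a reduced Bogoliubov-Dirac-Fock equation. Models of this type, with an exchange term and an ultraviolet cut-off, were shown to be globally well-posed in \cite{HLS1} for massive particles in three dimensions. For graphene, ground states were constructed by Hainzl, Lewin and Sparber \cite{HLS2} and the dynamics by Borrelli and Morellini \cite{BM}. In these works the Dirac operator is postulated, and in the case of graphene a fixed cut-off stands in for the lattice. See also \cite{DSM} for scattering in a massless reduced Dirac-Fock equation. On the microscopic side, Canc\`es and Stoltz \cite{CS} solved the analogue of \eqref{micro} for three-dimensional insulators. The macroscopic limits found there and in \cite{CL} are linear dielectric laws, and they rest on the spectral gap. To our knowledge, a nonlinear dynamics of the Dirac sea has not previously been derived from a periodic Schr\"odinger model. The global well-posedness of \eqref{macro} without a cut-off, Theorem \ref{thm:gwp}, also appears to be new.

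The proof does not use an approximate solution. The Pauli principle and the energy bound confine all excitations to a neighborhood of the Dirac points, and this is enough to pass to the limit by compactness. The main difficulty is to show that the resulting finite energy solutions of \eqref{macro} are unique. The energy only controls $W$ in $\dot H^{1/2}$, half a derivative short of boundedness, and $[W,P_-^0]$ is not a Hilbert-Schmidt operator. We shall see that screening restores almost all of the missing half derivative, because $1/\epsilon$ vanishes on the cone $|z|=v|q|$, exactly where the density of electron-hole pairs is singular. The idea of inverting the linear response of a Fermi sea is taken from Lewin and Sabin \cite{LS}. We combine it with frequency dependent time intervals, as in \cite{KT}, and absorb the remaining logarithmic loss by Yudovich's argument \cite{Yu}.

\medskip

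The plan of the paper is the following. Section \ref{sec:pre} contains our assumptions on the crystal and estimates which are uniform in $\eps$. Two-scale limits of operators and states are studied in Section \ref{sec:multi}. In Section \ref{sec:math} we define solutions and prove their uniqueness. Global well-posedness and the main theorem follow in Section \ref{sec:stab}, and Section \ref{sec:weak} treats weak external fields.

\section{Mathematical preliminaries}\label{sec:pre}

\subsection{Honeycomb lattice potentials and Dirac points}

Let $\Lambda\subset\R^2$ be the equilateral triangular lattice, $Y$ a period cell, and $\Lambda^*$ the dual lattice. Let $\pm\K$ be two opposite vertices of the Brillouin zone; they are not congruent modulo $\Lambda^*$. A honeycomb lattice potential is a smooth, real, $\Lambda$-periodic function which is even and invariant under the rotation by $2\pi/3$. We equip $L^2_{\rm per}=L^2(\R^2/\Lambda)$ with the inner product $|Y|^{-1}\int_Y\overline fg$ and consider on it
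\[
H(k)=(-i\nabla+k)^2+V_{\rm per},\quad k\in\R^2.
\]

\begin{hyp}\label{ass}
$V_{\rm per}$ is a honeycomb lattice potential, and there is $\mu_\ast\in\R$ such that:
\begin{enumerate}
\item The space $\ker(H(\K)-\mu_\ast)$ has an orthonormal basis $\varphi_1,\varphi_2$ which, for some $\lambda_\#\ne0$ and all $p\in\R^2$, satisfies
\[
\Big(2\langle\varphi_j,p\cdot(-i\nabla+\K)\varphi_l\rangle\Big)_{j,l}=D_\K(p):=\begin{pmatrix}0&\overline{\lambda_\#}(p_1+ip_2)\\ \lambda_\#(p_1-ip_2)&0\end{pmatrix}.
\]
\item $\mu_\ast$ is not an eigenvalue of $H(k)$ for $k\notin\{\pm\K\}+\Lambda^*$.
\end{enumerate}
\end{hyp}

Condition (1) says that $\K$ is a Dirac point, and it holds generically \cite{FW1}. Condition (2) says that the crystal is a semi-metal. By the main theorem of \cite{FLW}, both hold for honeycomb arrays of sufficiently deep atomic wells of the type considered there. We refer to \cite{Ca} for the corresponding question for self-consistent potentials.

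The functions $\varphi_3=\overline{\varphi_1}$ and $\varphi_4=\overline{\varphi_2}$ satisfy (1) at $-\K$, with the matrix $D_{-\K}(p)=-\overline{D_\K(p)}$. We put $D(p)=D_\K(p)\oplus D_{-\K}(p)$, $D=D(-i\nabla)$ and $v=|\lambda_\#|$, so that
\begin{equation}\label{clifford}
D(p)^2=v^2|p|^2,\qquad\tr D(p)=0,\qquad\tr\big(D(p)D(p')\big)=4v^2p\cdot p'.
\end{equation}
By degenerate perturbation theory, the two eigenvalues of $H(\K+k)$ close to $\mu_\ast$ are $\mu_\ast\pm v|k|+\mathcal O(|k|^2)$, and the same holds at $-\K$. Together with (2) and compactness, this gives
\begin{equation}\label{cone}
|H(k)-\mu_\ast|\ge c\,{\rm dist}\big(k,\{\pm\K\}+\Lambda^*\big),\quad c>0.
\end{equation}

Fix a bounded fundamental cell $Y^*$ of $\Lambda^*$ which contains two disjoint discs of radius $\delta>0$ centered at $\pm\K$. The Bloch decomposition at scale $\eps$ reads
\[
u(x)=\frac1{2\pi}\int_{Y^*/\eps}e^{ip\cdot x}u_p\Big(\frac x\eps\Big)dp,\qquad\|u\|_{L^2}^2=\int_{Y^*/\eps}\|u_p\|^2_{L^2_{\rm per}}dp,
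\]
and $h^\eps$ acts on $u_p$ as $\eps^{-1}(H(\eps p)-\mu_\ast)$. By the Cauchy-Schwarz inequality, an operator $B$ with fibers $B(p)$ satisfies
\begin{equation}\label{fiber}
\|B\|^2_{L^2\to L^\infty}\le\frac1{4\pi^2}\int_{Y^*/\eps}\|B(p)\|^2_{L^2_{\rm per}\to L^\infty}dp.
\end{equation}
We write $\HS$ for the Hilbert-Schmidt class. Any bounded $B:L^2\to L^\infty$ has a kernel in $L^\infty_xL^2_y$, and hence
\begin{equation}\label{DP}
\|\phi B\|_\HS\le C\|\phi\|_{L^2}\|B\|_{L^2\to L^\infty}.
\end{equation}

\subsection{Uniform estimates near the Fermi level}

We set $h^0=D$ and treat all $\eps\in[0,1]$ together, usually dropping the superscript. Constants are independent of $\eps$ unless we say otherwise. Let
\[
P_-=\one(h<0),\quad P_+=1-P_-,\quad S=P_+-P_-,\quad A=(1+|h|)^{1/2}.
\]
Let $\cV$ be the domain of $A$, and $\cD=\bigcup_{s>0}\Ran\one(|h|\le s)$. The Fourier transform in $x$ is unitary. All potentials are real valued, and $\dot H^{1/2}$ is realized as a subspace of $L^4(\R^2)$.

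\begin{lemma}\label{lem:dos}
Let $s>0$ and $\Pi_s=\one(-2s\le h<-s)$. Then $\Pi_s=0$ unless $\eps s\le C$, and for $\phi\in H^\infty(\R^2)$,
\begin{equation}\label{dos}
\|\one(|h|\le s)\|_{L^2\to L^\infty}\le Cs,\qquad\|[h,\phi]\Pi_s\|_\HS\le Cs\big(\|\nabla\phi\|_{L^2}+\eps\|\Delta\phi\|_{L^2}\big).
\end{equation}
In particular, $\ker h=\{0\}$.
\end{lemma}

\begin{proof}
For $\eps=0$ this is Bernstein's inequality and \eqref{DP}. Let $\eps>0$. The first claim follows from $h\ge-C/\eps$. By \eqref{cone}, the fibers of $\one(|h|\le s)$ vanish outside a set of measure $C\min(s,1/\eps)^2$. They map $L^2_{\rm per}$ to $H^2_{\rm per}\subset L^\infty$ with norm at most $C(1+\eps s)$, so \eqref{fiber} gives the first estimate. For $\eps s\le C$, elliptic regularity shows that the fibers of $\eps\nabla\Pi_s$ are uniformly bounded from $L^2_{\rm per}$ to $L^\infty$. Thus $\|\eps\nabla\Pi_s\|_{L^2\to L^\infty}\le Cs$. It remains to apply \eqref{DP} to $[h,\phi]=-2\nabla\phi\cdot\eps\nabla-\eps\Delta\phi$.
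\end{proof}

\begin{lemma}\label{lem:sob}
For $u\in\cV$ and $\phi\in\dot H^{1/2}$,
\begin{equation}\label{sob}
\|u\|_{L^4}\le C\||h|^{1/2}u\|_{L^2},\qquad\|\phi u\|_{L^2}\le C\|\phi\|_{\dot H^{1/2}}\||h|^{1/2}u\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
We use the argument of \cite{CX}. Assume $\||h|^{1/2}u\|_{L^2}=1$. Summing \eqref{dos} over dyadic shells gives $\|\one(|h|\le s)u\|_{L^\infty}\le C_1s^{1/2}$. With $s=(\lambda/2C_1)^2$, the set $\{|u|>\lambda\}$ therefore has measure at most $4\lambda^{-2}\|\one(|h|>s)u\|_{L^2}^2$. Integrating against $4\lambda^3d\lambda$, we find
\[
\|u\|_{L^4}^4\le C\int_0^\infty\|\one(|h|>s)u\|_{L^2}^2\,ds=C.
\]
The second estimate follows from H\"older's inequality.
\end{proof}

The next lemma bounds the polarizability of the sea. For the Dirac operator, an estimate of this kind was obtained in \cite{HLS2} by explicit computation.

\begin{lemma}\label{lem:pol}
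For $\phi\in\dot H^{1/2}$, the operator $\Gamma_\phi=P_+\phi P_-|h|^{-1/2}$ satisfies
\begin{equation}\label{pol}
\|\Gamma_\phi\|_\HS\le C\|\phi\|_{\dot H^{1/2}}.
\end{equation}
If $\phi$ is a Schwartz function and $L>0$, then
\begin{equation}\label{tail}
\|\one(|h|>L)\Gamma_\phi\|_\HS+\|\Gamma_\phi\one(|h|>L)\|_\HS\le C_\phi L^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi\in H^\infty$, $L\ge0$ and $B=\one(h>L)\phi\Pi_s$. Then $hB-Bh=\one(h>L)[h,\phi]\Pi_s$, and $\langle B,hB-Bh\rangle_\HS\ge(L+s)\|B\|_\HS^2$. Hence, by \eqref{dos},
\begin{equation}\label{sylv}
\|\one(h>L)\phi\Pi_s\|_\HS\le\frac{Cs}{L+s}\big(\|\nabla\phi\|_{L^2}+\eps\|\Delta\phi\|_{L^2}\big).
\end{equation}
We apply this with $L=0$ to the part of $\phi$ with frequencies $|q|\le s$, recalling that $\eps s\le C$. For the remaining part we use \eqref{DP} and the first bound in \eqref{dos}. This yields
\[
\|P_+\phi\Pi_s\|_\HS^2\le C\int\min(|q|,s)^2|\widehat\phi(q)|^2dq.
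\]
Multiplying by $s^{-1}$ and summing over $s\in2^\Z$ gives \eqref{pol}, which extends to $\dot H^{1/2}$ by density and \eqref{sob}. By \eqref{sylv}, the squares of the two terms in \eqref{tail} are bounded by $C_\phi\sum_ss(L+s)^{-2}$ and by $C_\phi\sum_{s>L/2}s^{-1}$. Both sums are $\mathcal O(1/L)$.
\end{proof}

\subsection{States and their densities}

\begin{definition}
A {\bf state} is a self-adjoint operator $Q$ such that $0\le\gamma:=P_-+Q\le1$ and such that, with $X_Q=P_+QP_+-P_-QP_-\ge0$, the quantities
\[
\cN(Q)=\Tr X_Q,\qquad\cT(Q)=\sup_{L>0}\Tr\big(\min(|h|,L)X_Q\big)
\]
are finite. We write $\cM=\cN+\cT$.
\end{definition}

Thus $\cN$ is the number of electrons and holes, and $\cT$ is their kinetic energy. Put $Z=(\gamma-\gamma^2)^{1/2}$. Expanding $\gamma^2$ as in \cite{BBHS}, we find
\begin{equation}\label{pauli}
X_Q=Q^2+Z^2,\qquad\cM(Q)=\|AQ\|_\HS^2+\|AZ\|^2_\HS.
\end{equation}
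States need not be of trace class, so we define their density by duality. For $\phi\in\dot H^{1/2}$ let $\beta_Q(\phi)=\Tr(\Gamma_\phi|h|^{1/2}Q)$, and set $\rho_Q=\rho^{\rm d}_Q+\rho^{\rm o}_Q$, where
\begin{equation}\label{rho}
\langle\rho^{\rm d}_Q,\phi\rangle=\langle Q,\phi SQ\rangle_\HS+\langle Z,\phi SZ\rangle_\HS,\qquad\langle\rho^{\rm o}_Q,\phi\rangle=2\,{\rm Re}\,\beta_Q(\phi).
\end{equation}
The first part is the density of the trace class operator $SX_Q=P_+QP_++P_-QP_-$. The second is linear in $Q$, and is defined for every self-adjoint $Q$ with $AQ\in\HS$.

Fix $\chi\in C_c(\R;[0,1])$ with $\chi=1$ on $[-1,1]$, and let $\phi_L=\chi(h/L)\phi\chi(h/L)$. The last estimate below shows that $\rho_Q$ is the limit of the ordinary densities of $\chi(h/L)Q\chi(h/L)$, and that this limit is uniform in $\eps$.

\begin{lemma}\label{lem:rho}
For all states and all $\phi\in\dot H^{1/2}$,
\begin{equation}\label{rho1}
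\|\rho_Q^{\rm d}\|_{\dot H^{-1/2}}+\|\rho_Q^{\rm d}\|_{L^2}\le C\cM(Q),\qquad|\beta_Q(\phi)|\le C\cT(Q)^{1/2}\|\phi\|_{\dot H^{1/2}}.
\end{equation}
If $\cM(Q_1),\cM(Q_2)\le M$, then
\begin{equation}\label{rho2}
\|\rho^{\rm d}_{Q_1}-\rho^{\rm d}_{Q_2}\|_{\dot H^{-1/2}}\le CM^{1/2}\big(\|Q_1-Q_2\|_\HS+\|Z_1-Z_2\|_\HS\big).
\end{equation}
If $\phi$ is a Schwartz function, then
\begin{equation}\label{rho3}
|\langle\rho_Q,\phi\rangle-\Tr(\phi_LQ)|+|\beta_Q(\phi)-\Tr(P_+\phi_LP_-Q)|\le C_\phi L^{-1/2}(1+\cM(Q)).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sob}, $|\langle B,\phi SB'\rangle_\HS|$ is bounded by a constant times each of
\[
\|\phi\|_{\dot H^{1/2}}\|B\|_\HS\|AB'\|_\HS,\quad\|\phi\|_{\dot H^{1/2}}\|AB\|_\HS\|B'\|_\HS,\quad\|\phi\|_{L^2}\|AB\|_\HS\|AB'\|_\HS.
\]
With \eqref{pol} and \eqref{pauli}, this proves \eqref{rho1} and \eqref{rho2}. The second term in \eqref{rho3} is estimated by \eqref{tail}. For the first, write
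\[
\Tr(\phi_LQ)=\langle Q,\phi_LSQ\rangle_\HS+\langle Z,\phi_LSZ\rangle_\HS+2\,{\rm Re}\Tr(P_+\phi_LP_-Q),
\]
and use $\phi\in L^\infty$ and $\|(1-\chi(h/L))B\|_\HS\le L^{-1/2}\|AB\|_\HS$ for $B=Q,Z$.
\end{proof}

\section{Two-scale asymptotics}\label{sec:multi}

\subsection{Convergence of the Hamiltonians}

Let $\Phi_j(y)=e^{i\K\cdot y}\varphi_j(y)$ for $j=1,2$, and $\Phi_j(y)=e^{-i\K\cdot y}\varphi_j(y)$ for $j=3,4$. For $\alpha\in L^2(\R^2;\C^4)$ we define
\[
(\cJ^\eps\alpha)(x)=\sum_{j=1}^4\alpha^\eps_j(x)\Phi_j\Big(\frac x\eps\Big),\qquad\alpha^\eps=\one(\eps|\nabla|\le\delta)\alpha.
\]
The Bloch decomposition shows that $(\cJ^\eps)^*\cJ^\eps=\one(\eps|\nabla|\le\delta)$.

\begin{lemma}\label{lem:resolvent}
For every $F\in C_c(\R)$, the operator $F(h^\eps)-\cJ^\eps F(D)(\cJ^\eps)^*$ tends to zero as $\eps\to0$, both in the norm $L^2\to L^2$ and in the norm $L^2\to L^\infty$.
\end{lemma}

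\begin{proof}
By \eqref{cone}, there is $M$ such that for small $\eps$ the fibers of both operators vanish except at the points $\pm\K/\eps+p$ with $|p|\le M$. By symmetry we only consider $+\K$. Let $\iota:\C^2\to L^2_{\rm per}$ be the isometry defined by $\varphi_1,\varphi_2$. The two fibers are $F(\mathfrak h)$ and $\iota F(D_\K(p))\iota^*$, where $\mathfrak h=\eps^{-1}(H(\K+\eps p)-\mu_\ast)$.

Let $\pi_\eps$ be the spectral projection of $H(\K+\eps p)$ for its two eigenvalues near $\mu_\ast$. Then $\pi_\eps=\iota\iota^*+\mathcal O(\eps)$ as a map $L^2_{\rm per}\to H^2_{\rm per}$, and $\pi_\eps\mathfrak h$ is bounded, uniformly in $\eps$ and $|p|\le M$. Since $\mathfrak h\iota=(2p\cdot(-i\nabla+\K)+\eps|p|^2)\iota$, Assumption \ref{ass} gives
\[
\pi_\eps\mathfrak h=\pi_\eps\mathfrak h\,\iota\iota^*+\mathcal O(\eps)=\iota D_\K(p)\iota^*+\mathcal O(\eps).
\]
The other eigenvalues of $\mathfrak h$ have modulus at least $c/\eps$. Thus, for small $\eps$, $F(\mathfrak h)=\pi_\eps F(\pi_\eps\mathfrak h)$. This converges to $\iota F(D_\K(p))\iota^*$ as a map $L^2_{\rm per}\to H^2_{\rm per}$, uniformly in $|p|\le M$. We conclude by \eqref{fiber}.
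\end{proof}

It is convenient to treat two kinds of sequences at once:
\begin{enumerate}
\item[(A)] $h_n=h^{\eps_n}$ with $0<\eps_n\to0$, $h=D$ and $\cJ_n=\cJ^{\eps_n}$;
\item[(B)] $h_n=h=h^\eps$ for a fixed $\eps\in[0,1]$, and $\cJ_n=1$.
\end{enumerate}
In both cases we write $f_n\to f$ if $\|f_n-\cJ_nf\|_{L^2}\to0$. For uniformly bounded operators we write $B_n\wto B$ if $\cJ_n^*B_n\cJ_n\to B$ in the weak operator topology. This means that $\langle f_n,B_ng_n\rangle\to\langle f,Bg\rangle$ whenever $f_n\to f$ and $g_n\to g$.

\begin{lemma}\label{lem:conv}
Let $F,F_1,F_2$ be bounded functions on $\R$ which are continuous on $\R\setminus\{0\}$. In both cases {\rm (A)} and {\rm (B)}, the following holds.
\begin{enumerate}
\item If $f_n\to f$, then $F(h_n)f_n\to F(h)f$.
\item If $\widehat\phi\in C_c^\infty$ and $F_2$ has bounded support, then
\[
\|F_1(h_n)\phi F_2(h_n)-\cJ_nF_1(h)\phi F_2(h)\cJ_n^*\|_\HS\to0.
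\]
\item Let $f=F(h)f$ with $F\in C_c(\R)$, and put $f_n=F(h_n)\cJ_nf$. Then $f_n\to f$ and $h_nf_n\to hf$. Moreover, $W_nf_n\to Wf$ whenever $W_n\wto W$ weakly in $\dot H^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $F\in C_c(\R)$ this follows from Lemma \ref{lem:resolvent}. In general we may assume that $f_n=\cJ_nf$ and, by density, that $f=F_0(h)f$ with $F_0\in C_c(\R\setminus\{0\})$. Then $F(h_n)f_n=(FF_0)(h_n)f_n+o(1)$, and $FF_0\in C_c(\R)$.

(2) Choose $F_0\in C_c(\R)$ with $F_0F_2=F_2$. For large $n$ we have $\phi\cJ_nF_0(h)=\cJ_n\phi F_0(h)$, since the frequency cut-off in $\cJ_n$ is inactive. By Lemma \ref{lem:resolvent} and \eqref{DP}, $\phi F_0(h_n)=\cJ_nB\cJ_n^*+o(1)$ in $\HS$, where $B=\phi F_0(h)\in\HS$. Now approximate $B$ by operators of finite rank and use (1).

(3) The first two claims follow from (1). By Lemma \ref{lem:resolvent}, $f_n-\cJ_nf$ tends to zero in $L^2\cap L^\infty$, hence in $L^4$. For large $n$ we also have $|\cJ_nf|\le C|f|$ pointwise. Multiplication by $f\in L^4$ is compact from $\dot H^{1/2}$ to $L^2$, by Rellich's theorem. Therefore $W_nf_n=W\cJ_nf+o(1)$. Finally, if $\widehat\phi\in C_c^\infty$, then $\phi\cJ_nf=\cJ_n\phi f$ for large $n$, so that
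\[
\limsup_n\|W\cJ_nf-\cJ_nWf\|_{L^2}\le C\|W-\phi\|_{L^4}\|f\|_{L^4}.
\]
The right hand side can be made arbitrarily small.
\end{proof}

\subsection{Convergence of states}

\begin{definition}\label{def:conv}
Let $Q_n$ be states for $h_n$. We say that $Q_n$ converges {\bf weakly} to $Q$ if $\sup_n\cM(Q_n)<\infty$ and $Q_n\wto Q$. We say that it converges {\bf strongly} if, in addition,
\[
\cN(Q_n)\to\cN(Q),\qquad\cT(Q_n)\to\cT(Q),\qquad\|\rho_{Q_n}-\rho_Q\|_{\dot H^{-1/2}}\to0.
\]
\end{definition}

Since $\|Q_n\|\le1$, every sequence with $\sup_n\cM(Q_n)<\infty$ has a weakly convergent subsequence.

\begin{proposition}\label{prop:weak}
Let $Q_n$ converge weakly to $Q$. Then $Q$ is a state,
\[
\cN(Q)\le\liminf_n\cN(Q_n),\qquad\cT(Q)\le\liminf_n\cT(Q_n),
\]
$\rho_{Q_n}\wto\rho_Q$ weakly in $\dot H^{-1/2}$, and $\beta_{Q_n}(\phi)\to\beta_Q(\phi)$ for all $\phi\in\dot H^{1/2}$. If also $\cN(Q_n)\to\cN(Q)$, then $\|Q_n-\cJ_nQ\cJ_n^*\|_\HS\to0$.
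\end{proposition}

\begin{proof}
By Lemma \ref{lem:conv}(1), $\gamma_n\wto P_-+Q$, so $0\le P_-+Q\le1$. In the same way $F(h_n)X_{Q_n}F(h_n)\wto F(h)X_QF(h)$ for $F=1$ and for $F=\min(|\cdot|,L)^{1/2}$. These operators are nonnegative and $\|\cJ_n\|\le1$, so Fatou's lemma gives the two inequalities.

The sequence $Q_n$ is bounded in $\HS$, and thus $\cJ_n^*Q_n\cJ_n$ converges to $Q$ weakly in $\HS$. Let $\widehat\phi\in C_c^\infty$. By Lemma \ref{lem:conv}(2), both traces in \eqref{rho3} converge for fixed $L$. The error in \eqref{rho3} is uniform in $n$, so $\langle\rho_{Q_n},\phi\rangle$ and $\beta_{Q_n}(\phi)$ converge to the stated limits. By \eqref{rho1} this extends to all $\phi\in\dot H^{1/2}$.

For the last claim, let $E$ be the orthogonal projection onto a finite dimensional subspace of $\cD$. For large $n$, $E^{(n)}=\cJ_nE\cJ_n^*$ is an orthogonal projection, and by \eqref{pauli},
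\[
\|Q_n-E^{(n)}Q_nE^{(n)}\|_\HS^2\le4\Tr\big((1-E^{(n)})X_{Q_n}\big)\longrightarrow4\Tr\big((1-E)X_Q\big).
\]
The limit also bounds $\|Q-EQE\|_\HS^2$, and it is small for suitable $E$. It remains to note that $E^{(n)}Q_nE^{(n)}-\cJ_nEQE\cJ_n^*\to0$ in $\HS$, because $E$ has finite rank.
\end{proof}

We also need approximations of finite rank. For each $j\in\Z$ choose an orthonormal basis of $\Ran\one(j\le h<j+1)$ whose elements have spectral support away from $0$. Enumerate the union of these bases as $e_1,e_2,\dots$, and let $E_n$ be the projection onto the span of $e_1,\dots,e_n$. Then $E_n$ commutes with the integer part of $h$. Hence it commutes with $P_\pm$, and $E_n\to1$ strongly in $L^2$, in $\cV$ and in the domain of $h$.

\begin{lemma}\label{lem:recovery}
For every state $Q$, the states $E_nQE_n$ converge strongly to $Q$. Every state for $D$ is the strong limit, as $\eps\to0$, of states for $h^\eps$.
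\end{lemma}

\begin{proof}
The operator $Q_n=E_nQE_n$ is a state, because $P_-+Q_n=E_n\gamma E_n+(1-E_n)P_-$. We have $X_{Q_n}=E_n(Q^2+Z^2)E_n$, and $AE_nQ\to AQ$, $AE_nZ\to AZ$, $AQ_n\to AQ$ in $\HS$. The first claim follows from \eqref{pol} and the bounds in the proof of Lemma \ref{lem:rho}.

By a diagonal argument, it suffices to prove the second claim for a finite sum $Q=\sum c_{jl}|e_j\rangle\langle e_l|$. Apply Lemma \ref{lem:conv}(3) to each $e_j$, with $F$ supported on one side of the origin. The resulting vectors lie in $\Ran P_\pm^\eps$ when $e_j\in\Ran P^0_\pm$, and their Gram matrix tends to the identity. Orthonormalizing them within $\Ran P^\eps_+$ and within $\Ran P_-^\eps$, we get vectors $e_j^\eps$ for which the conclusions of Lemma \ref{lem:conv}(3) still hold. Then $Q^\eps=\sum c_{jl}|e^\eps_j\rangle\langle e^\eps_l|$ is a state, $Q^\eps\wto Q$, $\cN(Q^\eps)=\cN(Q)$, and $\cT(Q^\eps)=\Tr(h^\eps Q^\eps)\to\cT(Q)$. Moreover $\Tr(\phi^\eps Q^\eps)\to\Tr(\phi Q)$ whenever $\phi^\eps\wto\phi$ in $\dot H^{1/2}$, which means that the densities converge in norm.
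\end{proof}

\section{Mathematical framework for the Hartree dynamics}\label{sec:math}

\subsection{Finite energy solutions}

From now on we also make the following assumption. It allows, for example, point charges which move at a positive distance from the plane of the crystal.

\begin{hyp}\label{assU}
$\kappa>0$ and $U\in C^1(\R;\dot H^{1/2})\cap L^2_{\rm loc}(\R;\dot H^1)$.
\end{hyp}

The next definition covers \eqref{micro} for $\eps>0$ and \eqref{macro} for $\eps=0$.

\begin{definition}\label{def:sol}
A {\bf solution} is a family of states $Q(t)$, $t\in\R$, which is continuous in the weak operator topology, has locally bounded $\cM(Q(t))$, and is such that $B=\gamma=P_-+Q$ satisfies
\begin{equation}\label{weak}
i\frac d{dt}\langle f,Bg\rangle=\langle\cH f,Bg\rangle-\langle f,B\cH g\rangle\quad\text{for all }f,g\in\cD
\end{equation}
in the sense of distributions. Here $\cH=h+W$ and $W=U+2\pi\kappa|\nabla|^{-1}\rho_Q$.
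\end{definition}

Note that $2\pi|\nabla|^{-1}$ is the convolution with $1/|x|$. By Proposition \ref{prop:weak}, $W$ is weakly continuous and locally bounded in $\dot H^{1/2}$. For self-adjoint $B$ with $AB\in\HS$ we understand $[W,B]=WB-(WB)^*$. By \eqref{sob},
\begin{equation}\label{comm}
\|[W,B]\|_\HS\le C\|W\|_{\dot H^{1/2}}\|AB\|_\HS,\qquad\langle B,[W,B]\rangle_\HS=0.
\end{equation}
The equations are reversible. Time reversal is implemented by complex conjugation for $\eps>0$, and by $\alpha\mapsto(\overline{\alpha_3},\overline{\alpha_4},\overline{\alpha_1},\overline{\alpha_2})$ for $\eps=0$. It therefore suffices to prove uniqueness forward in time. In the statements of this section which concern solutions, constants may depend on $U$ and on the bound for $\cM$ on $[0,1]$.

\begin{lemma}\label{lem:Z}
Let $Q_1,Q_2$ be solutions with $Q_1(0)=Q_2(0)$, and let $V=W_1-W_2$. Then
\begin{equation}\label{Zdiff}
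\|Z_1(t)-Z_2(t)\|_\HS\le C\int_0^t\|V\|_{\dot H^{1/2}}\,ds,\quad0\le t\le1.
\end{equation}
If $\eps>0$, then $Q_1=Q_2$.
\end{lemma}

\begin{proof}
We first show that, for any solution, \eqref{weak} holds with $B=\gamma^j$ for all $j\ge0$. This is clear for $j=0,1$; assume it for some $j\ge1$. By \eqref{pauli}, $\gamma$ is locally bounded as an operator on $\cV$. For $g\in\cD$, \eqref{weak} thus says that $\gamma^jg\in L^\infty_{\rm loc}(\R;\cV)\cap W^{1,\infty}_{\rm loc}(\R;\cV')$, with $i\partial_t(\gamma^jg)=\cH\gamma^jg-\gamma^j\cH g$. In particular, $\gamma$ is strongly continuous. The Leibniz rule is valid for the pairing of two such functions, and it gives
\[
i\frac d{dt}\langle\gamma f,\gamma^jg\rangle=-\langle\cH\gamma f-\gamma\cH f,\gamma^jg\rangle+\langle\gamma f,\cH\gamma^jg-\gamma^j\cH g\rangle.
\]
This is \eqref{weak} for $\gamma^{j+1}$. By the Weierstrass theorem, \eqref{weak} holds for every continuous function of $\gamma$, and so for $Z$.

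Consequently, $B=Z_1-Z_2$ solves $i\partial_tB=[h,B]+[W_1,B]+[V,Z_2]$. The last two terms are locally bounded in $\HS$, so $e^{ith}Be^{-ith}$ is locally Lipschitz in $\HS$. Differentiating the square of its norm and using \eqref{comm}, we obtain \eqref{Zdiff}.

Similarly, $R=Q_1-Q_2$ solves
\begin{equation}\label{Req}
i\partial_tR=[h,R]+[V,P_-]+[W_1,R]+[V,Q_2].
\end{equation}
If $\eps>0$, then $|h|P_-$ is bounded. By \eqref{pol},
\[
\|[V,P_-]\|_\HS\le C_\eps\|V\|_{\dot H^{1/2}},\qquad\|\rho^{\rm o}_R\|_{\dot H^{-1/2}}\le C_\eps\|R\|_\HS.
\]
Hence $\|R\|_\HS$ obeys the bound \eqref{Zdiff} with a constant $C_\eps$, while $\|V\|_{\dot H^{1/2}}\le C_\eps(\|R\|_\HS+\|B\|_\HS)$ by \eqref{rho2}. Gronwall's lemma gives $R=0$ on $[0,1]$, and we can iterate.
\end{proof}

\subsection{Screening by the Dirac sea}

For the rest of this section $\eps=0$. Both bounds involving $C_\eps$ now fail, and we replace them by a space-time estimate.

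Let $P_\pm(k)=\frac12(1\pm D(k)/(v|k|))$, and let $|\cdot|$ denote the Frobenius norm of a matrix. For a fixed momentum transfer $q\ne0$, put $m=v|q|$, $\ell=\pi\kappa|q|/4$, and
\[
b_\pm(k)=P_\pm(k+q)P_\mp(k),\qquad\Omega(k)=v(|k+q|+|k|).
\]
By \eqref{clifford},
\[
\theta(k):=|b_\pm(k)|^2=1-\frac{(k+q)\cdot k}{|k+q||k|}.
\]
We introduce elliptic coordinates $\xi\ge1$, $|\tau|\le1$ by $|k+q|+|k|=|q|\xi$ and $|k+q|-|k|=|q|\tau$. On each of the two half-planes bounded by the line $\R q$,
\[
\theta=\frac{2(1-\tau^2)}{\xi^2-\tau^2},\qquad dk=\frac{|q|^2}4\frac{(\xi^2-\tau^2)\,d\xi\,d\tau}{\sqrt{(\xi^2-1)(1-\tau^2)}}.
\]
Integrating in $\tau$, we see that the image of the measure $\theta\,dk$ under $\Omega$ is
\begin{equation}\label{pairs}
\nu(\omega)\,d\omega,\qquad\nu(\omega)=\frac{\pi|q|^2}{2\sqrt{\omega^2-m^2}},\quad\omega>m.
\end{equation}

For functions of time we write $\widetilde\psi(\omega)=\int e^{i\omega t}\psi(t)\,dt$ and define
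\[
\|\psi\|_w^2=\int_\R|\widetilde\psi|^2w\,\frac{d\omega}{2\pi},\qquad\|\psi\|_{1/w}^2=\int_\R\frac{|\widetilde\psi|^2}w\,\frac{d\omega}{2\pi},\qquad w(\omega)=\frac{|\omega^2-m^2|^{1/2}}{|\omega|+m}.
\]
Since $w\le1$, we have $\|\psi\|_w\le\|\psi\|_{L^2}\le\|\psi\|_{1/w}$. Since $1/w\in L^1+L^\infty$, the space $L^2(w\,d\omega)$ embeds into $L^1+L^2$, so the norm $\|\cdot\|_w$ controls the $L^2$ norm on bounded time intervals.

\begin{lemma}\label{lem:scalar}
The following estimates hold with constants depending only on $\kappa$ and $v$.
\begin{enumerate}
\item For every interval $I$, $\|\one_I\psi\|_w\le C\|\psi\|_w$ and $\|\one_I\psi\|_{1/w}\le C\|\psi\|_{1/w}$.
\item For compactly supported $\psi\in L^2(\R)$ and $\zeta\in L^2(\R^2)$,
\[
\int\theta\,|\widetilde\psi(\pm\Omega)|^2dk\le C|q|\|\psi\|^2_{1/w},\qquad\Big\|\int e^{\mp it\Omega}\theta^{1/2}\zeta\,dk\Big\|_w^2\le C|q|\|\zeta\|_{L^2}^2.
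\]
\item Let $I=[0,T]$ and $\psi\in L^2(I)$, and let $J_0$ be the Bessel function. The equation
\begin{equation}\label{volterra}
u(t)+\ell\int_0^tJ_0(m(t-s))u(s)\,ds=\psi(t),\quad t\in I,
\end{equation}
has a unique solution $u\in L^2(I)$, and $\|\one_Iu\|_{1/w}\le C\|\one_I\psi\|_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The weight $w$ is comparable to $\min(1,|\omega/m-1|,|\omega/m+1|)^{1/2}$. Hence the product of the averages of $w$ and $1/w$ over an interval is bounded, uniformly in the interval and in $m$. By \cite{HMW}, this $A_2$ condition implies that the Hilbert transform is bounded on $L^2(w\,d\omega)$ and on $L^2(w^{-1}d\omega)$. Multiplication by $\one_{(t_0,\infty)}$ acts on $\widetilde\psi$ as a linear combination of the identity and the Hilbert transform, conjugated by $e^{it_0\omega}$.

(2) The first bound follows from \eqref{pairs}, because $\nu\le C|q|/w$. For the second, let $\varrho$ and $\nu_\zeta$ be the densities of the images of $\theta^{1/2}\zeta\,dk$ and $|\zeta|^2dk$ under $\Omega$. The function in question is $\int e^{\mp it\omega}\varrho(\omega)\,d\omega$. By the Cauchy-Schwarz inequality $|\varrho|^2\le\nu\nu_\zeta$, so $\int|\varrho|^2w\le C|q|\int\nu_\zeta=C|q|\|\zeta\|_{L^2}^2$.

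(3) This is a Volterra equation with a bounded kernel, so it is uniquely solvable. For ${\rm Im}\,z>0$ we have
\[
\int_0^\infty e^{izt}J_0(mt)\,dt=\frac1r,\qquad r=\sqrt{m^2-z^2},\quad{\rm Re}\,r>0.
\]
The symbol of \eqref{volterra} is therefore $1+\ell/r=\epsilon(z,q)$. As $\ell>0$, we have $|r+\ell|^2\ge|r|^2+\ell^2$. Thus $1/\epsilon=r/(r+\ell)$ is bounded and analytic in the upper half-plane. By the Paley-Wiener theorem, $u$ is the restriction to $I$ of the function with Fourier transform $\epsilon^{-1}\widetilde{\one_I\psi}$. On the real axis $|\omega|\le|r|+m$, and $m/\ell$ does not depend on $q$. Hence
\[
\frac1{|\epsilon(\omega,q)|}\le\frac{C|r|}{|\omega|+m}=Cw(\omega).
\]
So the multiplier $1/\epsilon$ is bounded from $\|\cdot\|_w$ to $\|\cdot\|_{1/w}$, and we conclude by (1).
\end{proof}

For $B\in\HS$, let $B_q(k)$ be the kernel of $B$ in Fourier space at the point $(k+q,k)$, and set
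\[
\|B_q\|^2=\int|B_q(k)|^2dk,\qquad\|B\|_{(s)}^2=\int|q|^{2s}\|B_q\|^2dq.
\]
Then $\|B\|_{(0)}=\|B\|_\HS$ and $\|B^*\|_{(s)}=\|B\|_{(s)}$. Since $|q|\le|k+q|+|k|$, a self-adjoint $B$ satisfies
\begin{equation}\label{sA}
\|B\|_{(s)}\le C\|AB\|_\HS,\quad0\le s\le\tfrac12.
\end{equation}

Consider now the linear system
\begin{equation}\label{lin}
i\partial_tR=[D,R]+[V,P_-]+\Theta,\qquad V=G+2\pi\kappa|\nabla|^{-1}\rho^{\rm o}_R
\end{equation}
on $[0,T]$, where the first equation is tested against vectors in $\cD$. We assume that $R$ is self-adjoint and weakly continuous, that $AR$ is bounded in $\HS$, that $\Theta\in L^1(0,T;\HS)$, and that $V,G\in L^2(0,T;\dot H^{1/2})$. In Fourier space the first equation reads
\begin{equation}\label{ode}
i\partial_tR_q=D(k+q)R_q-R_qD(k)+\frac1{2\pi}\widehat V(t,q)(b_+-b_-)+\Theta_q.
\end{equation}
We use the version of the kernel given by Duhamel's formula. For almost every $(q,k)$ it solves the ordinary differential equation \eqref{ode} on all of $[0,T]$.

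\begin{proposition}\label{prop:screen}
For almost every $q$ and every interval $I=[t_0,t_1]\subset[0,T]$,
\begin{multline}\label{screen}
\|R_q(t_1)\|+|q|^{1/2}\|\widehat V(\cdot,q)\|_{L^2(I)}\\
\le C\Big(\|R_q(t_0)\|+\int_I\|\Theta_q\|\,dt+|q|^{1/2}\|\widehat G(\cdot,q)\|_{L^2(I)}\Big),
\end{multline}
where $C$ depends only on $\kappa$ and $v$.
\end{proposition}

\begin{proof}
Let $\eta_\pm=\tr(b_\pm^*R_q)$ and $f_\pm=\tr(b_\pm^*\Theta_q)$, so that $|\eta_\pm|\le\theta^{1/2}|R_q|$ and $|f_\pm|\le\theta^{1/2}|\Theta_q|$. By \eqref{pairs}, $\int\theta\,\Omega^{-1}dk=C|q|$, and $\Omega|R_q|^2$ is integrable in $(t,q,k)$. Hence $\eta_\pm$ is integrable in $(t,k)$ for almost every $q$. Writing the trace in \eqref{rho} in Fourier variables, we find for almost every $(t,q)$
\begin{equation}\label{rhoo}
\widehat{\rho^{\rm o}_R}(t,q)=\frac1{2\pi}\int(\eta_++\eta_-)\,dk.
\end{equation}
Fix $q$ outside the exceptional null sets, which do not depend on $I$. We may assume that the right hand side of \eqref{screen} is finite and, after a translation, that $t_0=0$.

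By \eqref{ode}, $i\partial_t\eta_\pm=\pm\Omega\eta_\pm\pm\theta\widehat V/2\pi+f_\pm$. Solving these equations and integrating over $\{\Omega\le L\}$ gives
\begin{equation}\label{trunc}
\int_{\Omega\le L}(\eta_++\eta_-)\,dk=\sigma_L(t)-\frac1\pi\int_0^t\int_m^L\sin(\omega(t-s))\nu(\omega)\,d\omega\,\widehat V(s,q)\,ds,
\end{equation}
where
\[
\sigma_L(t)=\sum_\pm\int_{\Omega\le L}\Big(e^{\mp it\Omega}\eta_\pm(0)-i\int_0^te^{\mp i(t-s)\Omega}f_\pm(s)\,ds\Big)dk.
\]
We apply parts (1) and (2) of Lemma \ref{lem:scalar} and Minkowski's inequality, using the interval $[s,t_1]$ for the contribution of $f_\pm(s)$. This shows that $\one_I\sigma_L$ is a Cauchy family for $\|\cdot\|_w$ as $L\to\infty$, and that its limit $\sigma\in L^2(I)$ satisfies
\begin{equation}\label{sigma}
\|\one_I\sigma\|_w\le C|q|^{1/2}\Big(\|R_q(0)\|+\int_I\|\Theta_q\|\,dt\Big).
\end{equation}
By the Mehler-Sonine formula,
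\[
\lim_{L\to\infty}\int_1^L\frac{\sin(t\xi)}{\sqrt{\xi^2-1}}\,d\xi=\frac\pi2J_0(t),\quad t>0.
\]
These integrals are bounded uniformly in $L$ and $t$, because $(\xi^2-1)^{-1/2}-\xi^{-1}$ is integrable. We can thus let $L\to\infty$ in \eqref{trunc}. With \eqref{rhoo} we obtain
\[
\widehat{\rho^{\rm o}_R}(t,q)=\frac{\sigma(t)}{2\pi}-\frac{|q|^2}8\int_0^tJ_0(m(t-s))\widehat V(s,q)\,ds.
\]
Consequently, $u=\widehat V(\cdot,q)$ solves \eqref{volterra} with
\begin{equation}\label{psi}
\psi=\widehat G(\cdot,q)+\kappa|q|^{-1}\sigma.
\end{equation}
By Lemma \ref{lem:scalar}(3) and \eqref{sigma}, $|q|^{1/2}\|\one_Iu\|_{1/w}$ is bounded by the right hand side of \eqref{screen}. This proves the estimate for $\widehat V$. Finally, Duhamel's formula for \eqref{ode} gives
\[
|R_q(t_1,k)|\le|R_q(0,k)|+\int_I|\Theta_q(t,k)|\,dt+\frac{\theta^{1/2}}{2\pi}\sum_\pm\big|\widetilde{\one_Iu}(\pm\Omega)\big|.
\]
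By Lemma \ref{lem:scalar}(2), the norm of the last term in $L^2(dk)$ is at most $C|q|^{1/2}\|\one_Iu\|_{1/w}$.
\end{proof}

\subsection{Uniqueness for the Dirac-Hartree equation}

We shall need a product estimate with an explicit constant.

\begin{lemma}\label{lem:product}
Let $0<a\le s\le\frac12$, let $W\in\dot H^{1/2}\cap\dot H^{1-a}$, and let $B$ be self-adjoint with $AB\in\HS$. Then, with an absolute constant $C$,
\[
\|[W,B]\|_{(s-a)}\le Ca^{-1/2}\|W\|_{\dot H^{1-a}}\|B\|_{(s)}.
\]
\end{lemma}

\begin{proof}
The sharp Sobolev inequality \cite{Li} in $\R^2$ states that
\[
\|u\|^2_{L^{2/(1-s)}}\le(4\pi)^{-s}\frac{\Gamma(1-s)}{\Gamma(1+s)}\|u\|_{\dot H^s}^2,\quad0<s<1.
\]
The constant is $\mathcal O(1/(1-s))$. With H\"older's inequality this gives
\begin{equation}\label{prod0}
\|Wu\|_{L^2}\le Ca^{-1/2}\|W\|_{\dot H^{1-a}}\|u\|_{\dot H^a},\quad0<a\le\tfrac12.
\end{equation}
To bound $Wu$ in $\dot H^{s-a}$ we may assume $\widehat W,\widehat u\ge0$. By the subadditivity of $|q|^{s-a}$,
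\[
\|Wu\|_{\dot H^{s-a}}\le\|(|\nabla|^{s-a}W)u\|_{L^2}+\|W|\nabla|^{s-a}u\|_{L^2}\le Ca^{-1/2}\|W\|_{\dot H^{1-a}}\|u\|_{\dot H^s}.
\]
Here we used \eqref{prod0} with $s$ in place of $a$ for the first term. Now define $u_k$ by $\widehat{u_k}(q)=B_q(k)$. Then $(WB)_q(k)=\widehat{Wu_k}(q)$, and it remains to square the last inequality and integrate in $k$.
\end{proof}

\begin{proposition}\label{prop:reg}
Let $Q$ be a solution for $\eps=0$. There is a constant $C$ such that
\[
\|W\|_{L^2(0,1;\dot H^{1-a})}\le Ca^{-1/2}\quad\text{for all }a=2^{-j},\ j\ge1.
\]
\end{proposition}

\begin{proof}
The pair $(Q,W)$ solves \eqref{lin} with $\Theta=[W,Q]$ and $G=U+2\pi\kappa|\nabla|^{-1}\rho_Q^{\rm d}$. By \eqref{comm}, $\Theta$ is bounded in $\HS$. By \eqref{rho1}, $G\in L^2(0,1;\dot H^{1/2}\cap\dot H^1)$. Let $x(q)$ and $y(q)$ be the norms of $\|Q_q(\cdot)\|$ and $\|\Theta_q(\cdot)\|$ in $L^2(0,1)$.

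Fix $q$ and an integer $n\ge1$. In each interval $(\frac{j-1}n,\frac jn)$, $1\le j\le n$, choose a time at which $\|Q_q\|^2$ does not exceed its mean over that interval. These times divide $[0,1]$ into intervals of length at most $2/n$. We apply \eqref{screen} on each of them, use the Cauchy-Schwarz inequality for the source term, and sum the squares:
\[
|q|\|\widehat W(\cdot,q)\|_{L^2(0,1)}^2\le C\Big(\|Q_q(0)\|^2+nx(q)^2+\frac{y(q)^2}n+|q|\|\widehat G(\cdot,q)\|^2_{L^2(0,1)}\Big).
\]
The infimum of $nx^2+y^2/n$ over $n$ is at most $x^2+2xy$. We insert this bound, multiply by $|q|^{1-2a}=|q|^{1/2}|q|^{1/2-2a}$ and integrate in $q$. Write $M(a)=\|W\|_{L^2(0,1;\dot H^{1-a})}$. For $a\le\frac14$, \eqref{sA} and Lemma \ref{lem:product} yield
\begin{align*}
M(a)^2&\le C+C\Big(\int_0^1\|Q\|_{(1/2)}^2dt\Big)^{1/2}\Big(\int_0^1\|[W,Q]\|^2_{(1/2-2a)}dt\Big)^{1/2}\\
&\le C+Ca^{-1/2}M(2a),
\end{align*}
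with $C$ independent of $a$. Hence the numbers $c_j=2^{-j/2}M(2^{-j})$ satisfy $c_{j+1}^2\le C(1+c_j)$. Since $c_1$ is finite, they are bounded.
\end{proof}

The growth $a^{-1/2}$ is exactly what Yudovich's argument can absorb.

\begin{proposition}\label{prop:unique}
Two solutions for $\eps=0$ which agree at one time agree at all times.
\end{proposition}

\begin{proof}
By continuity, translation and reversal of time, it suffices to show that $Q_1(0)=Q_2(0)$ implies $Q_1(t)=Q_2(t)$ for small $t>0$. By \eqref{Req}, $R=Q_1-Q_2$ and $V=W_1-W_2$ solve \eqref{lin} with
\[
\Theta=[W_1,R]+[V,Q_2],\qquad G=2\pi\kappa|\nabla|^{-1}(\rho^{\rm d}_{Q_1}-\rho^{\rm d}_{Q_2}).
\]
For $0\le t\le1$ let
\[
y(t)=\sup_{[0,t]}\big(\|R\|_\HS+\|Z_1-Z_2\|_\HS\big)+\|V\|_{L^2(0,t;\dot H^{1/2})}.
\]
We take the norm of \eqref{screen} in $L^2(dq)$ and add \eqref{Zdiff}. Estimating $G$ by \eqref{rho2} and $[V,Q_2]$ by \eqref{comm}, we get
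\[
y(t)\le C\sqrt t\,y(t)+C\int_0^t\|[W_1,R]\|_\HS\,ds.
\]
For small $t$ the first term can be absorbed. Let $a=2^{-j}$. By H\"older's inequality and \eqref{sA},
\[
\|R\|_{(a)}\le\|R\|_{(0)}^{1-2a}\|R\|_{(1/2)}^{2a}\le Cy^{1-2a}.
\]
Lemma \ref{lem:product} with $s=a$ therefore gives
\[
y(t)\le\Xi(t):=Ca^{-1/2}\int_0^t\|W_1\|_{\dot H^{1-a}}\,y^{1-2a}\,ds.
\]
For every $\lambda>0$, the derivative of $(\Xi+\lambda)^{2a}$ is at most $2Ca^{1/2}\|W_1\|_{\dot H^{1-a}}$. We integrate, let $\lambda\to0$ and use Proposition \ref{prop:reg}. This gives $y(t)^{2a}\le C'\sqrt t$ with $C'$ independent of $a$. If $C'\sqrt t<1$, then $a\to0$ shows that $y(t)=0$.
\end{proof}

\section{Convergence of the nonlinear dynamics}\label{sec:stab}

The energy of a state $Q$ at time $t$ is the nonnegative quantity
\[
\cE(t,Q)=\cT(Q)+\frac1{4\pi\kappa}\|W\|^2_{\dot H^{1/2}},\qquad W=U(t)+2\pi\kappa|\nabla|^{-1}\rho_Q.
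\]
Up to a term independent of $Q$, this is the sum of the kinetic, external and Coulomb energies. We shall prove that every solution obeys the balance laws
\begin{align}
\cE(t,Q(t))&=\cE(t_0,Q(t_0))+\frac1{2\pi\kappa}\int_{t_0}^t\langle\partial_sU,W\rangle_{\dot H^{1/2}}\,ds,\label{energy}\\
\cN(Q(t))&=\cN(Q(t_0))+4\int_{t_0}^t{\rm Im}\,\beta_{Q(s)}(W(s))\,ds.\label{number}
\end{align}
In view of \eqref{rho1}, they imply the bounds
\begin{equation}\label{apriori}
\Big|\frac{d\cE}{dt}\Big|\le C\|\partial_tU\|_{\dot H^{1/2}}\,\cE^{1/2},\qquad\Big|\frac{d\cN}{dt}\Big|\le C\cE,
\end{equation}
uniformly in $\eps\in[0,1]$.

To construct solutions we use the projections $E_n$ of Lemma \ref{lem:recovery}. A {\it Galerkin solution} is a family of states $Q_n=E_nQ_nE_n$ such that $\gamma_n=P_-+Q_n$ solves
\[
i\partial_t\gamma_n=[\cH_n,\gamma_n],\qquad\cH_n=E_n(h+W_n)E_n,\qquad W_n=U+2\pi\kappa|\nabla|^{-1}\rho_{Q_n}.
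\]
Here $\langle\rho_{Q_n},\phi\rangle=\Tr(\phi Q_n)$ and $E_n$ commutes with $P_-$, so this is a finite dimensional differential equation for $Q_n$. Its flow conjugates $\gamma_n$ by unitary operators. It is therefore global and preserves states. We have $\cT(Q_n)=\Tr(hQ_n)$ and $\cN(Q_n)=\Tr(SQ_n)$, and
\[
\Tr\big((h+W_n)\partial_tQ_n\big)=0,\qquad\Tr(S\partial_tQ_n)=-i\Tr([S,W_n]Q_n)=4\,{\rm Im}\,\beta_{Q_n}(W_n).
\]
Thus Galerkin solutions satisfy \eqref{energy} and \eqref{number}.

\begin{lemma}\label{lem:compact}
Let $Q_n$ be either solutions for $h_n$ which satisfy \eqref{energy} and \eqref{number}, in case {\rm (A)} or {\rm (B)}, or Galerkin solutions, in case {\rm (B)}. Assume that $Q_n(t_0)$ converges weakly to $Q_0$. Then there is a solution $Q$ for $h$ with $Q(t_0)=Q_0$, and $Q_n(t_n)$ converges weakly to $Q(t)$ whenever $t_n\to t$.
\end{lemma}

\begin{proof}
By \eqref{rho1} and \eqref{apriori}, $\cM(Q_n(t))$ and $\|W_n(t)\|_{\dot H^{1/2}}$ are bounded uniformly in $n$ on bounded time intervals. For exact solutions put $\cH_n=h_n+W_n$, and associate with $f\in\cD$ the vectors $f_n$ of Lemma \ref{lem:conv}(3). For Galerkin solutions take $f_n=E_nf$. In either case $f_n\to f$, the vectors $\cH_n(t)f_n$ are bounded in $L^2$, and for $f,g\in\cD$,
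\begin{equation}\label{weakn}
i\frac d{dt}\langle f_n,\gamma_ng_n\rangle=\langle\cH_nf_n,\gamma_ng_n\rangle-\langle f_n,\gamma_n\cH_ng_n\rangle.
\end{equation}
The functions $\langle f_n,Q_n(\cdot)g_n\rangle$ are therefore locally Lipschitz, uniformly in $n$. We apply the Arzel\`a-Ascoli theorem to a countable dense set of pairs $(f,g)$. This gives a subsequence and a weakly continuous family $Q(t)$ such that $Q_n(t_n)\wto Q(t)$ whenever $t_n\to t$.

By Proposition \ref{prop:weak}, $Q(t)$ is a state, $\cM(Q(t))$ is locally bounded, and $W_n(t)\wto W(t)$, where $W$ is the potential of $Q$. Lemma \ref{lem:conv}(3) then gives $\cH_n(t)f_n\to(h+W(t))f$ for every $t$. For Galerkin solutions we also use that $E_nf\to f$ in the domain of $h$, and hence in $L^4$. By dominated convergence, \eqref{weakn} turns into \eqref{weak}, so $Q$ is a solution. It is unique by Lemma \ref{lem:Z} and Proposition \ref{prop:unique}. Hence the whole sequence converges.
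\end{proof}

We can now solve the Cauchy problem. The case $\eps=0$ of the next theorem is the global well-posedness of \eqref{macro} without a cut-off.

\begin{theorem}\label{thm:gwp}
Let Assumptions \ref{ass} and \ref{assU} hold, and let $\eps\in[0,1]$. For every state $Q_0$ there is a unique solution $Q$ on $\R$ with $Q(0)=Q_0$. It satisfies \eqref{energy} and \eqref{number}. The map $(t,Q_0)\mapsto Q(t)$ is sequentially continuous for both weak and strong convergence of states. In particular, $Q\in C(\R;\HS)$ and $W\in C(\R;\dot H^{1/2})$.
\end{theorem}

\begin{proof}
Uniqueness was proved in Section \ref{sec:math}. Existence follows from Lemma \ref{lem:compact}, applied to the Galerkin solutions with data $E_nQ_0E_n$.

To prove the balance laws, fix $t_0$ and let $Q_n$ be the Galerkin solutions with $Q_n(t_0)=E_nQ(t_0)E_n$. They converge to $Q$ weakly at all times, and strongly at $t_0$ by Lemma \ref{lem:recovery}. Hence the right hand side of \eqref{energy} for $Q_n$ converges to that for $Q$. By lower semi-continuity, $Q$ satisfies \eqref{energy} with ``$\le$'' in place of ``$=$''. This holds for all real $t$ and $t_0$, and exchanging them gives equality.

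It follows that $\cE(t,Q_n(t))\to\cE(t,Q(t))$. Each of the two terms of $\cE$ is lower semi-continuous, so each converges. Thus $W_n(t)\to W(t)$ in the norm of $\dot H^{1/2}$. By \eqref{rho1} and Proposition \ref{prop:weak}, $\beta_{Q_n}(W_n)\to\beta_Q(W)$ pointwise and locally boundedly in time. We obtain \eqref{number} with ``$\le$'', and again equality by exchanging $t$ and $t_0$.

Lemma \ref{lem:compact} now applies to arbitrary solutions, which gives weak continuity. We prove strong continuity for both cases (A) and (B). Let $Q_n$ be solutions whose data converge strongly to $Q_0$, and let $t_n\to t$. Then $Q_n(t_n)$ converges weakly to $Q(t)$. Since \eqref{energy} holds for $Q_n$ and for $Q$, we have $\cE(t_n,Q_n(t_n))\to\cE(t,Q(t))$. As before, this implies
\[
\cT(Q_n(t_n))\to\cT(Q(t)),\qquad\|W_n(t_n)-W(t)\|_{\dot H^{1/2}}\to0.
\]
In particular $W_n(s)\to W(s)$ in norm for each $s$, and \eqref{number} gives $\cN(Q_n(t_n))\to\cN(Q(t))$. So $Q_n(t_n)$ converges strongly to $Q(t)$. The last assertion of the theorem follows from Proposition \ref{prop:weak}.
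\end{proof}

We now come to our main result.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass} and \ref{assU} hold. Let $Q_0^\eps$ be states for $h^\eps$ such that
\[
\sup_\eps\big(\cN(Q^\eps_0)+\cT(Q_0^\eps)\big)<\infty,
\]
and assume that $(\cJ^\eps)^*Q_0^\eps\cJ^\eps\to Q_0$ in the weak operator topology as $\eps\to0$, which is always true along a subsequence. Let $Q^\eps$ and $Q$ be the global solutions of \eqref{micro} and \eqref{macro} with these initial data. Then, for every $t\in\R$,
\[
(\cJ^\eps)^*Q^\eps(t)\cJ^\eps\to Q(t)\ \text{weakly in }\HS,\qquad W^\eps(t)\to W(t)\ \text{weakly in }\dot H^{1/2}.
\]
If $Q_0^\eps$ converges strongly to $Q_0$ in the sense of Definition \ref{def:conv}, then, uniformly on every bounded time interval,
\[
\big\|Q^\eps(t)-\cJ^\eps Q(t)(\cJ^\eps)^*\big\|_\HS+\|W^\eps(t)-W(t)\|_{\dot H^{1/2}}+\big|\cT(Q^\eps(t))-\cT(Q(t))\big|\longrightarrow0.
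\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:weak}, $Q_0$ is a state. By Theorem \ref{thm:gwp}, all the solutions exist and satisfy the balance laws. Let $\eps_n\to0$. The first claim follows from Lemma \ref{lem:compact} in case (A) and Proposition \ref{prop:weak}.

Assume that the data converge strongly, and let $t_n\to t$. By the last step of the previous proof, $Q^{\eps_n}(t_n)$ converges strongly to $Q(t)$. Proposition \ref{prop:weak} then gives $\|Q^{\eps_n}(t_n)-\cJ_nQ(t)\cJ_n^*\|_\HS\to0$. Since $Q$, $W$ and $\cT(Q)$ are continuous in time, the expression in the second claim tends to zero along $(\eps_n,t_n)$. Bounded intervals are relatively compact, so the convergence is uniform.
\end{proof}

This proves \eqref{approx}. By Lemma \ref{lem:recovery}, every solution of \eqref{macro} is a strong limit of solutions of \eqref{micro}. The finite energy solutions of \eqref{macro} are therefore exactly the macroscopic limits of the Hartree dynamics of the crystal with bounded $\cM$.

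\begin{remark}
The method gives no rate of convergence, and none can hold uniformly over the data admitted here. It also does not cover the exchange term of Hartree-Fock theory. That term makes the effective Fermi velocity grow logarithmically with the cut-off \cite{HLS2}, so one would not expect a limit on the same time scale.
\end{remark}

\section{The case of weak external fields}\label{sec:weak}

We close by computing the response of an initially unperturbed crystal. For $t\ge0$, define $W_{\rm lin}$ by
\[
\widehat W_{\rm lin}(t,q)+\frac{\pi\kappa}4|q|\int_0^tJ_0\big(v|q|(t-s)\big)\widehat W_{\rm lin}(s,q)\,ds=\widehat U(t,q).
\]
After a Laplace transform in time, this says that $W_{\rm lin}=U/\epsilon$, with the dielectric function \eqref{diel}.

\begin{proposition}
Let Assumptions \ref{ass} and \ref{assU} hold, and let $\gamma^\eps(0)=P_-^\eps$. For every $T>0$ there is a constant $C_T$, independent of $U$, such that
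\[
\lim_{\eps\to0}\|W^\eps-W_{\rm lin}\|_{L^2(0,T;\dot H^{1/2})}\le C_T\|U\|^2_{C^1([0,T];\dot H^{1/2})}.
\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}, the limit equals the norm of $W-W_{\rm lin}$, where $Q(0)=0$. Let $\lambda$ be the norm of $U$ on the right hand side. By \eqref{apriori}, $\cE+\cM\le C_T\lambda^2$ on $[0,T]$. Hence \eqref{comm} and \eqref{rho1} give
\[
\|[W,Q]\|_\HS+\|\rho^{\rm d}_Q\|_{\dot H^{-1/2}}\le C_T\lambda^2.
\]
By \eqref{psi}, $\widehat W-\widehat W_{\rm lin}$ solves \eqref{volterra} with $\psi=\kappa|q|^{-1}(2\pi\widehat{\rho^{\rm d}_Q}+\sigma)$. Here $\sigma$ satisfies \eqref{sigma} with vanishing data and $\Theta=[W,Q]$. It remains to apply Lemma \ref{lem:scalar}(3), multiply by $|q|^{1/2}$ and take the norm in $L^2(dq)$.
\end{proof}

In particular, the lattice enters the macroscopic response only through $v$, and the static dielectric constant is $\epsilon(0,q)=1+\pi\kappa/(4v)$. We have neglected spin. For spin independent states it amounts to replacing $\kappa$ by $2\kappa$, which gives the familiar value $1+\pi\kappa/(2v)$.

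\end{document}
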